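\documentclass[11pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Kmc}{\mathcal{K}}
\newcommand{\Xf}{\mathfrak{X}}
\newcommand{\one}{\mathbf{1}}

\title[Regularization in arbitrary bidegree]{Regularization of Positive Closed Currents\\ of Arbitrary Bidegree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32U40, 32U25, 32C30, 32W20}
\keywords{positive closed current, regularization, Lelong number, tangent current}

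\begin{document}

\begin{abstract}
We prove that a positive closed current of any bidegree on a compact K\"ahler manifold can be approximated in its cohomology class, with arbitrarily small loss of positivity, by currents that are smooth outside proper analytic subsets. The Lelong numbers converge uniformly. In bidegree $(1,1)$, such approximations are due to Demailly. It follows that every positive closed current is a limit of analytic cycles whose coefficients are generically smooth positive forms. We also show that the excess intersection of a given current with all other currents is confined to one countable union of proper analytic subsets. The proof combines King's residue formula with Yau's theorem.
\end{abstract}
\maketitle

\section{Introduction}

Positive closed currents are usually handled through smooth approximations. Products, pull-backs and cohomological estimates are first made for smooth forms and then carried to the limit. The amount of positivity lost in the approximation therefore largely decides how much intersection theory survives.\medskip

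In bidegree $(1,1)$, the basic tool is Demailly's regularization theorem (\cite{Dem92}, \cite{Dem94}). If singularities along analytic subsets are allowed, the loss can be made arbitrarily small. This theorem is behind his self-intersection inequalities and the numerical characterization of the K\"ahler cone (\cite{DP}).\medskip

In higher bidegree, the available substitute is the theorem of Dinh-Sibony (\cite{DS04}): on a compact K\"ahler manifold, $T$ is a limit of differences $T_k^+-T_k^-$ of smooth positive closed forms of mass at most $C\|T\|$. It underlies the theories of superpotentials and tangent currents (\cite{DS10}, \cite{DS18}), but the negative part $T_k^-$ is not small. On domains, Ahn (\cite{Ahn}) built regularizing kernels from King's residue formula (\cite{King}) and related their lower order analogues to the $h$-dimension of tangent currents and to the Dinh-Sibony product; see also \cite{Ahn26}. To our knowledge, no regularization with small loss has been obtained for general currents of bidegree $(p,p)$ with $1<p<n$. Demailly's proofs rest on maxima and Bergman kernels of potentials, and neither is available there.\medskip

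The aim of this paper is to prove such a theorem. The word \emph{positive} may be read as weakly positive, positive or strongly positive, provided that it is read in the same way throughout.

\begin{theorem}\label{thm:main}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$ and let $T$ be a positive closed $(p,p)$-current on $X$, where $1\le p\le n$. There are closed real $(p,p)$-currents $T_k$ cohomologous to $T$, proper analytic subsets $Z_k\subset X$ and numbers $\varepsilon_k\to0$ such that
\begin{enumerate}
\item[(i)] $T_k\to T$ weakly and $T_k\ge-\varepsilon_k\omega^p$;
\item[(ii)] $T_k$ is smooth on $X\setminus Z_k$ and $\one_{Z_k}T_k=\one_{Z_k}T$;
\item[(iii)] the Lelong numbers $\nu(T_k,\cdot)$ converge to $\nu(T,\cdot)$ uniformly on $X$.
\end{enumerate}
\end{theorem}

One cannot take $\varepsilon_k=0$, even for $p=1$ (\cite{FT}). For $p>1$, the sets $Z_k$ cannot be found among the upper level sets of the Lelong numbers of $T$. Indeed, let $D$ be the exceptional divisor in the blow-up of $\P^3$ at a point. The current $\omega\wedge[D]$ has no positive Lelong number. Its class has negative product with $\{D\}$, so it is not a limit of smooth positive closed forms.\medskip

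Demailly asked whether strongly positive closed currents with rational class are limits of effective cycles (\cite{Dem82}), and Babaee-Huh showed that they need not be (\cite{BH}). Theorem \ref{thm:main} gives an approximation by cycles once forms are allowed as coefficients.

\begin{theorem}\label{thm:cycles}
Every positive closed current $T$ on $X$ is a weak limit of finite sums of positive closed currents $\theta\wedge[V]$. Here $V\subseteq X$ is an irreducible analytic subset, and $\theta$ is a smooth positive closed form of finite mass on a non-empty Zariski open subset of the regular part of $V$. If $T$ has no mass on proper analytic subsets, only $V=X$ is needed.
\end{theorem}

\begin{corollary}\label{cor:simple}
If all proper analytic subsets of $X$ are finite, then every positive closed current on $X$ is a weak limit of smooth positive closed forms. In particular, the classes of strongly positive closed currents are stable under the cup product.
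\end{corollary}

This applies to very general deformations of Hilbert schemes of points on a K3 surface (\cite{Ver}). The estimates behind Theorem \ref{thm:main} also control non-proper intersections. Let $\Delta$ be the diagonal of $X^2$ and $\pi_\Delta$ the projection of its normal bundle onto $\Delta\cong X$.

\begin{theorem}\label{thm:proper}
Let $T$ be a strongly positive closed $(p,p)$-current on $X$. There is a countable union $\Sigma$ of proper analytic subsets, depending only on $T$, with the following property. For every strongly positive closed $(s,s)$-current $S$ with $p+s\le n$, each tangent current $\T$ of $T\otimes S$ along $\Delta$ has minimal $h$-dimension outside $\Sigma$. That is, $\T\wedge\pi_\Delta^*\omega^{n-p-s+1}$ has no mass on $\pi_\Delta^{-1}(X\setminus\Sigma)$.
\end{theorem}

We now describe the method. Let $u$ be the logarithm of the distance to $\Delta$. Near a point $y$, we smooth $T$ at the scale $e^{\psi(y)}$, using a kernel modeled on $(dd^c\max\{u,\psi\})^n$. Here $dd^c\psi\ge-K\omega$, and the poles of $\psi$ form the set on which $T$ is left untouched. More poles leave fewer singularities to be smoothed, but they make $K$ larger. We need a measure $c$ of the remaining singularities such that the loss is governed by $cK$, and a choice of $\psi$ for which $cK$ is small.

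To this end, we regard the convolutions of $T$ at all scales $|w|$ as a single form on $X\times\C^*$. Yau's theorem allows us to dominate this form by $(\omega+dd^c\Phi)^p$ for one function $\Phi$ on $X\times\C$. The slope of $\Phi$ in $\log|w|$ is the required quantity $c$, and it takes over the role that the Lelong number plays for $p=1$. Next, the partial Legendre transforms of a regularization of $\Phi$ have monotone Monge-Amp\`ere masses. The convergence of these masses yields $\psi$ with $cK\to0$. The negative part of the smoothed current is then bounded by $\varepsilon\Gamma^p$, where $\Gamma$ is a closed positive $(1,1)$-form of bounded mass on $\{\psi>-\infty\}$.\medskip

Section \ref{sec:kernel} constructs the kernels, Section \ref{sec:domination} proves the domination, and Section \ref{sec:radius} chooses $\psi$. Theorem \ref{thm:main} is proved in Section \ref{sec:proof} and the other statements in Section \ref{sec:applications}.\medskip

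Several ingredients come from earlier work. The kernels are global versions, with variable radius, of those in \cite{Ahn}, and the blow-up of the diagonal is used as in \cite{DS04}. The combination of Yau's theorem with the Hahn-Banach theorem follows Chiose and Popovici (\cite{Chi}, \cite{Pop}); see also \cite{DP} and \cite{Tos}. Legendre transforms and the gluing of Bergman kernels are used as in \cite{Dem92}, and the key lemma on masses is due to Darvas-Di Nezza-Lu (\cite{DDL}). Vigny's Lelong-Skoda transform (\cite{Vig}, see also \cite{DNN}) is an earlier reduction to bidegree $(1,1)$, designed to preserve Lelong numbers.

In bidegree $(1,1)$, Demailly obtains more than we do: his approximants have analytic singularities, located where $T$ has positive Lelong numbers. We do not identify $Z_k$ intrinsically, and we do not know whether the forms $\theta$ in Theorem \ref{thm:cycles} can be taken smooth on resolutions of $V$.\medskip

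\noindent{\bf Notations.} The manifold $X$ is connected, $q=n-p$ and $dd^c=\frac{i}{\pi}\partial\bar\partial$. Constants denoted by $C$ depend only on $X$, $T$ and choices made once and for all. We use the Skoda-El Mir theorem freely: a positive closed current of finite mass outside an analytic set extends by zero to a positive closed current. For this and other standard facts, see \cite{Dem12}.

Let $H$ be a real $(p,p)$-form at a point of a manifold of dimension $m$, and let $v=(v_1,\ldots,v_p)$ be vectors of type $(1,0)$. We define the number $H[v]$ by requiring that the pull-back of $H$ by $\zeta\mapsto\sum\zeta_jv_j$ be $H[v]\bigwedge_j i\,d\zeta_j\wedge d\bar\zeta_j$. The powers of a positive definite $(1,1)$-form $\Gamma$ are interior to the strongly positive cones. Hence, with a dimensional constant $C$,
\begin{align}
|H[v]|\le\textstyle\prod_j\Gamma[v_j]\ \text{ for all }v\quad&\Longrightarrow\quad C\Gamma^p\pm H\text{ is strongly positive},\label{eq:la1}\\
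H\text{ is weakly positive}\quad&\Longrightarrow\quad H[v]\le C\,\frac{H\wedge\Gamma^{m-p}}{\Gamma^m}\,\textstyle\prod_j\Gamma[v_j].\label{eq:la2}
\end{align}
For $z\in\C^n$, we write $\beta=\sum i\,dz_j\wedge d\bar z_j$ and $d\lambda(z)=\beta^n/n!$.

\section{Kernels with Variable Radius}\label{sec:kernel}

In this section, we smooth $T$ at a scale that depends on the point, and we isolate the term responsible for the loss of positivity.

\subsection{Charts and gluing}
Fix $N$ coordinate charts, indexed by $a$, each containing the closed ball of radius $5$. We write $B_a(s)$ for the ball of radius $s$ and assume that the balls $B_a(1)$ cover $X$. Let $\rho_a$ be a smooth potential of $\omega$ in the chart $a$. Let $\tau_a:X\to[-1,0]$ be smooth, equal to $0$ on $B_a(1)$ and to $-1$ outside $B_a(3/2)$.

Let $M$ be the regularized maximum of \cite[Lemma I.5.18]{Dem12}. It is smooth, convex and non-decreasing, its first partial derivatives sum to $1$, and its second derivatives are bounded. It lies between $\max$ and $\max+1$, and it ignores any entry that is at least $2$ below another.

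\begin{lemma}\label{lem:glue}
Let $f_a$ be quasi-psh functions on $B_a(2)$ with $dd^cf_a\ge-K\omega$ and $|f_a-f_{a'}|\le A$ on the overlaps, where $A\ge1$. Put $f=M\big((f_a+(A+2)\tau_a)_a\big)$, using at each point the indices for which $f_a$ is defined. Then $|f-f_a|\le A+1$ and $dd^cf\ge-(K+CA)\omega$. If the $f_a$ are smooth, then so is $f$, and at each point there is an index $a$ with
\[
dd^cf+(K+CA)\omega\ge N^{-1}(dd^cf_a+K\omega).
\]
The same holds with $X$ replaced by an open subset of $X$ or of $X\times\C$.
\end{lemma}

\begin{proof}
Outside $B_a(3/2)$, the entry of index $a$ is at least $2$ below the entry of any unit ball containing the point, so it is ignored. The assertions now follow from the properties of $M$. For the last inequality, choose $a$ so that the corresponding partial derivative of $M$ is at least $1/N$.
\end{proof}

\subsection{The kernel}
\begin{definition}
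A radius function of curvature $K\ge1$ is a function $\psi:X\to\R\cup\{-\infty\}$ with the following properties. The set $Z=\{\psi=-\infty\}$ is a proper analytic subset, $r=e^\psi$ is continuous, $\psi$ is smooth with $dd^c\psi\ge-K\omega$ on $X\setminus Z$, and
\[
\delta=\delta(\psi):=\sup_{X\setminus Z}\big(r+r|\nabla\psi|+r^2|\nabla^2\psi|\big)<\infty.
\]
We put $\omega_\psi=2K\omega+dd^c\psi$ on $X\setminus Z$.
\end{definition}

We have $\omega_\psi\ge K\omega$ and $\omega_\psi\ge\pm dd^c\psi$, and $r$ is $\delta$-Lipschitz. For $l\ge0$, we have $\delta(\psi-l)\le e^{-l}\delta(\psi)$. In the estimates below, we always assume that $\delta$ is smaller than a fixed small constant.\medskip

Denote the points of $X^2$ by $(x,y)$ and its projections by $\pi_1,\pi_2$. Let $\widehat{X^2}$ be the blow-up along $\Delta$ and $E$ the exceptional divisor. Choose a smooth function $u$ on $X^2\setminus\Delta$ that equals $\frac12\log\sum_a\varrho_a(y)|x-y|_a^2$ near $\Delta$. Here $(\varrho_a)$ is a partition of unity subordinate to $(B_a(2))$, and $|\cdot|_a$ is the norm in the chart $a$. The form $dd^cu$ on $X^2\setminus\Delta$ extends to a smooth closed form on $\widehat{X^2}$ in the class $-\{E\}$.

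Let $\kappa_0=1$. For $0<j<n$, let $\kappa_j$ be the pull-back by $\pi_2$ of the $j$-th Chern form of $X$. Let $\kappa_n$ be a smooth closed real $(n,n)$-form in the class $\{\Delta\}$. The class of $\sum_j\kappa_j\wedge(dd^cu)^{n-j}$ restricts to zero on $E=\P(T_X)$, by the relation that defines the Chern classes. Its direct image on $X^2$ is $-\{\Delta\}+\{\Delta\}=0$. By the formula for the cohomology of a blow-up, this class vanishes. The $\partial\bar\partial$-lemma thus gives a smooth real $(n-1,n-1)$-form $\eta$ on $\widehat{X^2}$ such that
\begin{equation}\label{eq:key}
\sum_{j=0}^n\kappa_j\wedge(dd^cu)^{n-j}=dd^c\eta\quad\text{on }X^2\setminus\Delta.
\end{equation}
On each fiber $\P^{n-1}$ of $E\to\Delta$, the form $dd^cu$ restricts to a Fubini-Study form $\alpha$, and $\eta$ restricts to $f\alpha^{n-1}$ with $|f|\le C_0$.

Choose $\Lambda>0$ and smooth functions $\chi,\chi_1$ on $\R$ as follows. The function $\chi$ is convex, vanishes on $(-\infty,-\Lambda]$ and equals the identity on $[\Lambda,\infty)$. The function $\chi_1$ vanishes on $(-\infty,-\Lambda/2]$ and equals $1$ on $[\Lambda/2,\infty)$. Finally,
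\begin{equation}\label{eq:chi}
n\chi''(\chi')^{n-1}\ge C_0|\chi_1''|.
\end{equation}
To achieve this, start with $\Lambda=1$ and $\chi''>0$ on $(-1,1)$, and pass to $\Lambda\chi(\cdot/\Lambda)$ and $\chi_1(\cdot/\Lambda)$. On $[-\Lambda/2,\Lambda/2]$, the two sides of \eqref{eq:chi} are then of order $\Lambda^{-1}$ and $\Lambda^{-2}$.

For a radius function $\psi=\psi(y)$, we define on $X\times(X\setminus Z)$
\[
\Theta_\psi=\sum_{j=0}^n\kappa_j\wedge\big(dd^c[\psi+\chi(u-\psi)]\big)^{n-j}-dd^c\big[\chi_1(u-\psi)\,\eta\big].
\]
This is a smooth closed real $(n,n)$-form, and by \eqref{eq:key} it vanishes where $u\ge\psi+\Lambda$. Therefore
\[
T_\psi:=(\pi_2)_*(\pi_1^*T\wedge\Theta_\psi)
\]
is a smooth closed $(p,p)$-form on $X\setminus Z$. Its value at $y_0$ depends only on the values of $\Theta_\psi$ at the points of $X\times\{y_0\}$. For $y_0\in B_a(2)\setminus Z$, we use near these points the holomorphic coordinates $(y,z)$ given by
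\begin{equation}\label{eq:coord}
x=y+w(y)z,\qquad w(y)=\exp\Big(\psi(y_0)+2\sum_j\frac{\partial\psi}{\partial y_j}(y_0)(y_j-y_{0,j})\Big).
\end{equation}

\begin{lemma}\label{lem:local}
There are $R\ge1$ and, for each chart, a smooth function $\Kmc(y,z)\ge0$ with $\int\Kmc(y,z)\,d\lambda(z)=1$, both independent of $\psi$, such that along $X\times\{y_0\}$
\[
\Theta_\psi=\Kmc(y_0,z)\,d\lambda(z)+\Theta'.
\]
Both terms vanish for $|z|\ge R$. The form $\Theta'$ is a sum of at most $C$ terms with coefficients bounded by $C$. Each term is either $r(y_0)\,d\lambda(z)$, or a product of factors $dz_j$, $d\bar z_j$, $dy_j$, $d\bar y_j$, $dd^c\psi$ in which at least one factor is of the last three kinds.
\end{lemma}

\begin{proof}
First treat $w$ as an independent variable. For $z\ne0$, the function $\tilde u=u(y+wz,y)-\log|w|$ and the pull-back of $\eta$ are smooth up to $w=0$. Now write $\psi=\log|w(y)|+e(y)$, so that $u-\psi=\tilde u-e$. At $y_0$, we have $e=0$, $de=0$ and $dd^ce=dd^c\psi$. Along $X\times\{y_0\}$, this gives
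\begin{align*}
dd^c[\psi+\chi(u-\psi)]&=dd^c\chi(\tilde u)+(1-\chi'(\tilde u))\,dd^c\psi,\\
dd^c[\chi_1(u-\psi)\eta]&=dd^c[\chi_1(\tilde u)\eta]-\chi_1'(\tilde u)\,dd^c\psi\wedge\eta.
\end{align*}
Hence $\Theta_\psi=\sum_j(dd^c\psi)^j\wedge\Theta^{(j)}$. The $\Theta^{(j)}$ are smooth forms in $(y,w,z)$, independent of $\psi$ and vanishing for $|z|\ge R$, in which we substitute $w=w(y)$.

We have $w(y_0)=r(y_0)$ and $dw=O(\delta)\,dy$. So every contribution has the shape allowed in $\Theta'$, except the restriction of $\Theta^{(0)}$ to $\{y=y_0,\ w=0\}$. On this set, the $\kappa_j$ with $j\ge1$ restrict to zero and $\tilde u$ is the logarithm of a Hermitian norm of $z$. The restriction is therefore
\[
\big(n\chi''(\tilde u)\chi'(\tilde u)^{n-1}-f\chi_1''(\tilde u)\big)\,d\tilde u\wedge d^c\tilde u\wedge\alpha^{n-1}.
\]
It is non-negative by \eqref{eq:chi}. Its integral is $1$, since $\int_\R n\chi''(\chi')^{n-1}=1$ and $\int_\R\chi_1''=0$.
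\end{proof}

Fix a smooth radial function $\vartheta:\C^n\to[0,1]$, equal to $1$ for $|z|\le R$ and to $0$ for $|z|\ge2R$. For $L\ge1$, we use the coordinates \eqref{eq:coord} to define a positive $(p,p)$-form at $y_0$ by
\begin{equation}\label{eq:P}
P_a(y_0)=(\pi_2)_*\big(\pi_1^*T\wedge\vartheta(z)(\beta+L\omega_\psi)^n\big)(y_0).
\end{equation}

\begin{proposition}\label{prop:transform}
The form $T_\psi$ has finite mass on $X\setminus Z$, and the following hold.
\begin{enumerate}
\item[(a)] The extension of $T_\psi$ by zero satisfies $T_\psi-\one_{X\setminus Z}T\to0$ weakly on $X$ as $\delta(\psi)\to0$, uniformly in $\psi$.
\item[(b)] Let $y_0\in Z\cap B_a(1)$. The normalized trace integrals of $T_\psi$ over small balls centered at $y_0$ have all their limit values within $C\delta$ of $\nu(\one_{X\setminus Z}T,y_0)$.
\item[(c)] If $\delta\le L^{-1/2}$, then $T_\psi\ge-CL^{-1/2}P_a$ on $B_a(2)\setminus Z$.
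\end{enumerate}
\end{proposition}

\begin{proof}
We have $r\,dz=dx-dy+O(\delta)$, $r\,dy=O(\delta)$ and $r^2dd^c\psi=O(\delta)$. So, in the coordinates $(x,y)$, Lemma \ref{lem:local} reads
\[
r(y)^{2n}\Theta_\psi=\Kmc\Big(y,\frac{x-y}{r(y)}\Big)\,d\lambda(x-y)+O(\delta),
\]
with support in $|x-y|\le Rr(y)$. On this support, $r(y)=(1+O(\delta))r(x)$. Fubini's theorem shows that $T_\psi$ has finite mass. It also shows that $\int_{X\setminus Z}T_\psi\wedge g=\langle T,g_\psi\rangle$ for every bounded $(q,q)$-form $g$, where $g_\psi=(\pi_1)_*(\Theta_\psi\wedge\pi_2^*g)$.

The form $g_\psi$ vanishes on $Z$. At $x\in B_a(1)\setminus Z$, its coefficients are integrals of those of $g$ against a positive measure of mass $1+O(\delta)$ on the ball $\{|y-x|\le2Rr(x)\}$. The error in this description is at most $C\delta\sup|g|$, where the supremum is over the same ball. For continuous $g$, this proves (a).

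For (b), note that $r(x)\le C\delta|x-y_0|$. Let $B_s$ be the ball of center $y_0$ and radius $s$, let $\beta_0$ be the Euclidean form of the chart, and take $g=\one_{B_s}\beta_0^q$. Then $g_\psi=h\beta_0^q+O(\delta)\one_{B_{2s}}$, where
\[
(1-C\delta)\one_{B_{(1-C\delta)s}\setminus Z}\le h\le(1+C\delta)\one_{B_{(1+C\delta)s}\setminus Z}.
\]
Divide by $s^{2q}$ and let $s\to0$. As the Lelong numbers of $T$ are bounded, we obtain (b).

For (c), use the metric $\beta+L\omega_\psi$. In this metric, $dy_j$ has norm at most $CL^{-1/2}$ and $dd^c\psi$ has norm at most $CL^{-1}$. Hence $\Theta'$ has norm at most $CL^{-1/2}$. By \eqref{eq:la1}, the form $\Theta_\psi+CL^{-1/2}\vartheta(z)(\beta+L\omega_\psi)^n$ is strongly positive along $X\times\{y_0\}$. Wedge it with $\pi_1^*T$ and integrate along the fiber.
\end{proof}

\section{Domination by a $(1,1)$-Current}\label{sec:domination}

In this section, we bound $P_a$ by the $p$-th power of a $(1,1)$-form. We express domination by inequalities that are linear in the $(1,1)$-current, so that they survive weak limits and averages.

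\begin{lemma}\label{lem:yau}
Let $(Y,\Omega)$ be a compact K\"ahler manifold of dimension $m$. Let $H$ be a continuous weakly positive $(p,p)$-form on an open subset $U\subset Y$. Suppose that $\int_UH\wedge\gamma^{m-p}$ is bounded as $\gamma$ runs over the K\"ahler forms in $\{\Omega\}$. Then a positive multiple of $\{\Omega\}$ contains a positive closed current $\gamma$ such that
\begin{equation}\label{eq:dom}
\gamma[v_1]+\cdots+\gamma[v_p]\ge H[v]^{1/p}
\end{equation}
in the sense of distributions, for all smooth $(1,0)$-vector fields $v_1,\ldots,v_p$ on $U$.
\end{lemma}

\begin{proof}
Let $I_0>0$ be an upper bound for the integrals, and put $V=\int_Y\Omega^m$. Take finitely many $p$-tuples $v^l$ of smooth vector fields with compact support in $U$. Put $g=\sum_lH[v^l]^{1/p}$ and $I=\int g\,\Omega^m$, and suppose that $I>0$.

By Yau's theorem (\cite{Yau}), there is a K\"ahler form $\gamma\in\{\Omega\}$ with $\gamma^m\ge\frac{V}{2I}\,g\,\Omega^m$. The function $F=H\wedge\gamma^{m-p}/\gamma^m$ satisfies $\int_UF\gamma^m\le I_0$. So its mean for the probability measure $g\,\Omega^m/I$ is at most $2I_0/V$, and $F\le4I_0/V$ on a set of probability at least $1/2$. On this set, \eqref{eq:la2} and the inequality between the geometric and arithmetic means give $g\le\frac A2\sum_{l,j}\gamma[v^l_j]$, where $A$ depends only on $m$ and $I_0/V$. Hence
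\begin{equation}\label{eq:finite}
\int\sum_{l,j}A\gamma[v_j^l]\,\Omega^m\ge\int\sum_lH[v^l]^{1/p}\,\Omega^m.
\end{equation}
If $I=0$, this holds for any K\"ahler form $\gamma$.

Let $\mathcal C$ be the compact convex set of positive closed currents in $A\{\Omega\}$. For a tuple $v$ with compact support, consider the continuous affine function
\[
\ell_v(\gamma)=\int\Big(\sum_j\gamma[v_j]-H[v]^{1/p}\Big)\Omega^m
\]
on $\mathcal C$. We have $\ell_{\sqrt tv}=t\ell_v$ for $t\ge0$. Suppose that the sets $\{\ell_v\ge0\}$ have no common point. By compactness, finitely many of them have no common point. By separation, a non-negative combination of the corresponding functions $\ell_v$ is negative on $\mathcal C$, which contradicts \eqref{eq:finite}. So some $\gamma\in\mathcal C$ satisfies $\ell_v(\gamma)\ge0$ for all $v$. Multiplying $v$ by arbitrary real test functions gives \eqref{eq:dom}.
\end{proof}

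In the chart $a$, consider the submersions $F_z(y,w)=y+wz$. On $B_a(4)\times\{0<|w|<w_0\}$, with $w_0=1/(20R)$, we define
\[
H_a=\int\vartheta(z)\,F_z^*T\,d\lambda(z),\qquad H_a^+=\int\vartheta(z/10)\,F_z^*T\,d\lambda(z).
\]
These $(p,p)$-forms are positive, invariant under rotations of $w$, and smooth, as one sees by the change of variable $x=y+wz$.

\begin{proposition}\label{prop:Phi}
After multiplying $T$ by a positive constant, there is an $\omega$-psh function $\Phi$ on $X\times\C$ with the following properties. It is invariant under rotations of $w$, it satisfies $\nu(\Phi,(y,0))=0$ for some $y\in X$, and \eqref{eq:dom} holds for $\gamma=\omega+dd^c\Phi$ and $H=H_a^+$ on $B_a(3)\times\{0<|w|<w_0\}$, for every $a$.
\end{proposition}

\begin{proof}
Let $Y=X\times\P^1$ and $\Omega=\omega+\frac12dd^c\log(1+|w|^2)$. Let $\Xf$ be the blow-up of $X^2\times\P^1$ along $\Delta\times\{0\}$, with a K\"ahler form $\widehat\Omega$. Let $\sigma:\Xf\to X$ and $\Pi:\Xf\to Y$ be the maps induced by $x$ and $(y,w)$. The map $\sigma$ is a submersion, since $\Xf$ is locally the product of an open set in the variable $x$ and the blow-up of the origin in the variables $(y-x,w)$. So $\sigma^*T$ is a positive closed current.

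The functions $(y,w,z)$, with $x=y+wz$, are coordinates on an open subset of $\Xf$, including at points with $w=0$. On compact subsets of it, $C\widehat\Omega^n-d\lambda(z)$ is strongly positive. Let $H$ be the sum of the forms $H_a^+$, each multiplied by a cut-off function of $y$ supported in $B_a(4)$ and equal to $1$ on $B_a(3)$. For every K\"ahler form $\gamma\in\{\Omega\}$, we obtain
\begin{equation}\label{eq:coh}
\int_{0<|w|<w_0}H\wedge\gamma^{q+1}\le C\int_{\Xf}\sigma^*T\wedge\widehat\Omega^n\wedge\Pi^*\gamma^{q+1}.
\end{equation}
The right hand side does not depend on $\gamma$, so Lemma \ref{lem:yau} applies.

After rescaling $T$, the resulting current lies in $\{\Omega\}$. We average it over the rotations of $w$, which preserves \eqref{eq:dom}. On $X\times\C$, it has the form $\omega+dd^c\Phi$ with $\Phi$ invariant. Finally, we subtract $\nu_0\log|w|$ from $\Phi$, where $\nu_0$ is the generic Lelong number of $\Phi$ along $X\times\{0\}$. By Siu's theorem, the new function is still $\omega$-psh, and the current is unchanged on $\{w\ne0\}$.
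\end{proof}

Our theorems are invariant under scaling of $T$, so we fix this normalization and this function $\Phi$. We write $t=\log|w|$. For $y\in B_a(3)$ and $t<0$, we put
\begin{align*}
\Psi_a(y,t)&=\sup\{(\Phi+\rho_a)(y+e^tz,e^t\zeta):|z|\le1,\ |\zeta|\le1\},\\
m_a(y,t)&=\Psi_a(y,t)-\Psi_a(y,t-1).
\end{align*}
The function $\Psi_a$ is psh in $(y,w)$, and it is convex and non-decreasing in $t$. It is continuous, because $\Psi_a(y',t)\le\Psi_a(y,\log(e^t+|y-y'|))$. As $t$ decreases to $-\infty$, $m_a(y,t)$ decreases to $\nu(\Phi,(y,0))$. In particular, $m_a\le C$ for $y\in B_a(2)$ and $t\le-1$.

A small ball in one chart lies in a ball of comparable radius in another. So the bound on $m_a$ gives a constant $t_0<0$ such that
\begin{equation}\label{eq:osc}
|\Psi_a(y,t)-\Psi_{a'}(y',t)|\le C\quad\text{for }y\in B_a(2),\ y'\in B_{a'}(2),\ |y-y'|_a\le e^t,\ t\le t_0.
\end{equation}
We take $t_0<\log w_0$. Let $\mu$ be a smooth probability measure on $\C^n\times\C$, invariant under rotations of each factor and supported in $\{|z|\le\frac12,\ \frac14\le|\zeta|\le\frac12\}$. We define
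\[
\Phi_a(y,w)=\int(\Phi+\rho_a)(y+wz,w\zeta)\,d\mu(z,\zeta).
\]
This function is smooth and psh for $w\ne0$. It depends only on $(y,t)$, and we also write it as $\Phi_a(y,t)$.

\begin{lemma}\label{lem:Phia}
For $y\in B_a(2)$ and $t\le t_0$, we have
\begin{enumerate}
\item[(a)] $H_a[v]\le C\prod_jdd^c\Phi_a[v_j]$ for all $v$;
\item[(b)] $0\le\Psi_a-\Phi_a\le Cm_a$ and $0\le\partial_t\Phi_a\le Cm_a$;
\item[(c)] $dd^c\Phi_a[(\xi,0)]\le Cm_ae^{-2t}|\xi|^2$ for all $\xi\in\C^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $(z,\zeta)$ in the support of $\mu$, let $G(y,w)=(y+wz,w\zeta)$. This map is a linear isomorphism, and $F_{z'}\circ G=F_{z+\zeta z'}$. If $|z''|\le2R$, then $|z''-z|/|\zeta|\le10R$. Therefore
\[
G^*H_a^+=|\zeta|^{-2n}\int\vartheta\Big(\frac{z''-z}{10\zeta}\Big)F_{z''}^*T\,d\lambda(z'')\ge H_a.
\]
Pull back \eqref{eq:dom} by $G$, using constant vector fields, and integrate against $\mu$. We get $\sum_jdd^c\Phi_a[v_j]\ge H_a[v]^{1/p}$. Rescaling the vectors $v_j$ separately gives (a).

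Fix $(y,t)$ and put $g(z,\zeta)=\Psi_a(y,t)-(\Phi+\rho_a)(y+e^tz,e^t\zeta)$. This function is non-negative and superharmonic on $\{|z|<1,\ |\zeta|<1\}$. Its infimum on $\{|z|,|\zeta|\le e^{-1}\}$ is $m_a(y,t)$. By the mean value inequality, its $L^1$-norm on $\{|z|,|\zeta|\le\frac34\}$ is at most $Cm_a(y,t)$. For $(z',\zeta')$ near $(0,1)$, we have
\[
\Phi_a(y+e^tz',e^t\zeta')=\Psi_a(y,t)-\int g(z'+\zeta'z,\zeta'\zeta)\,d\mu(z,\zeta),
\]
where the second argument of $\Phi_a$ is $w$. After a change of variables, derivatives in $(z',\zeta')$ fall on the density of $\mu$. So the last integral and its derivatives of order at most $2$ are bounded by $Cm_a(y,t)$ at $(0,1)$. This gives (b) and (c). The sign of $\partial_t\Phi_a$ comes from the fact that $\Phi_a$ is convex in $t$ and bounded above.
\end{proof}

Let $\psi\le t_0$ be a radius function. On $B_a(2)\setminus Z$, we put
\[
\varphi_a(y)=\Phi_a(y,\psi(y))-\rho_a(y).
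\]
Let $\gamma_a(y_0)\ge0$ be the value at $y_0$ of the pull-back of $dd^c\Phi_a$ by $y\mapsto(y,w(y))$, with $w(y)$ as in \eqref{eq:coord}. The function $\psi-\log|w(y)|$ vanishes at $y_0$ together with its differential. Hence
\begin{equation}\label{eq:gamma}
dd^c\varphi_a=\gamma_a-\omega+(\partial_t\Phi_a)\,dd^c\psi.
\end{equation}
By \eqref{eq:osc} and Lemma \ref{lem:Phia}(b), the functions $\varphi_a$ are bounded above and $|\varphi_a-\varphi_{a'}|\le C$ on the overlaps.

\begin{proposition}\label{prop:P}
At a point $y_0\in B_a(2)\setminus Z$, put $m=m_a(y_0,\psi(y_0))$. For every $L\ge1$, we have
\[
P_a\le C\,(\omega+\gamma_a+mL\omega_\psi)^p.
\]
\end{proposition}

\begin{proof}
Write $L\omega_\psi(y_0)=\sum_li\,\xi_l\wedge\bar\xi_l$, where $\xi=(\xi_1,\ldots,\xi_n)$ consists of $(1,0)$-forms in $y$. For an $n\times n$ matrix $Q$, put
\[
\Xi_Q=\bigwedge_ji\,(dz-Q\xi)_j\wedge\overline{(dz-Q\xi)_j}.
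\]
Let the entries of $Q$ be independent and uniformly distributed on the unit circle. Distinct minors of $Q$ are then orthogonal, and a minor of size $j$ has mean square $j!$. It follows that the mean of $n!\,\Xi_Q$ exceeds $(\beta+L\omega_\psi)^n$ by a strongly positive form.

Modulo the forms $(dz-Q\xi)_j$, we have $dx=dy+z\,dw+wQ\xi$. Hence
\[
(\pi_2)_*\big(\pi_1^*T\wedge\vartheta\,\Xi_Q\big)[v]=H_a[\tilde v],\qquad\tilde v_j=\big(v_j+wQ\xi(v_j),\,dw(v_j)\big),
\]
where $H_a$ is evaluated at $(y_0,w(y_0))$. By Lemma \ref{lem:Phia}(c),
\[
dd^c\Phi_a[\tilde v_j]\le2\gamma_a[v_j]+Cm|\xi(v_j)|^2=2\gamma_a[v_j]+CmL\omega_\psi[v_j].
\]
Lemma \ref{lem:Phia}(a) now gives $0\le P_a[v]\le C\prod_j(\gamma_a+mL\omega_\psi)[v_j]$. We conclude by \eqref{eq:la1}.
\end{proof}

\section{Choice of the Radius}\label{sec:radius}

Proposition \ref{prop:P} is useful when $mK$ is small, and the goal of this section is to arrange that.

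\begin{proposition}\label{prop:radius}
For every $\varepsilon>0$, there are $c>0$ and a radius function $\psi\le t_0$ of curvature $K$ such that $cK\le\varepsilon$ and
\[
m_a(y,\psi(y))\le c\quad\text{for all }a\text{ and all }y\in B_a(2)\setminus Z.
\]
The same then holds for $\psi-l$, for every $l\ge0$.
\end{proposition}

We need a crude form of Demailly's approximation by Bergman kernels. We include the proof because the derivative bounds and the uniformity of the constant matter.

\begin{lemma}\label{lem:bergman}
Let $h$ be a $K\omega$-psh function on $X$, where $K\ge1$. There is a radius function $\psi_0$ of curvature $CK$, with $C$ independent of $h$ and $K$, and a constant $C'$ such that
\[
\psi_0(y)\le\sup_{|y'-y|_a\le e^t}h(y')-nt+C'\quad\text{for }y\in B_a(2),\ t\le0.
\]
\end{lemma}

\begin{proof}
The function $h_a=h+K\rho_a$ is psh. Let $(g_l)$ be an orthonormal basis of the space of holomorphic functions on $B_a(3)$ that are square integrable for the weight $e^{-2h_a}$. This space is non-zero by the H\"ormander-Bombieri theorem. Put $J_a=(\sum|g_l|^2)^{1/2}$. Then $J_a(y)$ is the supremum of $|g(y)|$ over the unit ball of this space, and $\log J_a$ is psh. The mean value inequality gives the stated upper bound for $\log J_a$.

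Let $y\in B_a(2)\cap B_{a'}(2)$ and let $g$ be in this unit ball. Choose a cut-off function $\theta$ of uniform size, equal to $1$ near $y$ and supported in $B_a(3)\cap B_{a'}(3)$. By H\"ormander's estimate, we can solve $\bar\partial f=g\,\bar\partial\theta$ on $B_{a'}(3)$ with the weight $e^{-2h_{a'}}|x-y|^{-2n}$. The weight forces $f(y)=0$. Since $|h_a-h_{a'}|\le CK$, the holomorphic function $\theta g-f$ has norm at most $e^{CK}$ for the weight $e^{-2h_{a'}}$. Thus $J_a\le e^{CK}J_{a'}$ on the overlap.

The zero sets of the $J_a$ therefore define a proper analytic subset $Z$ of $X$. Lemma \ref{lem:glue} glues the functions $\log J_a$ on $X\setminus Z$ to a smooth function $\psi_0$ with $dd^c\psi_0\ge-CK\omega$. As $J_a$ is the norm of a holomorphic map to $\ell^2$, the functions $J_a|\nabla\log J_a|$ and $J_a^2|\nabla^2\log J_a|$ are bounded on $B_a(2)\setminus Z$. Since $e^{\psi_0}$ is comparable to $J_a$, we get $\delta(\psi_0)<\infty$.
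\end{proof}

We also use two published results. For a K\"ahler form $\theta$ and a $\theta$-psh function $U$, let $\mathrm{vol}(U)$ be the total mass of the non-pluripolar product $\langle(\theta+dd^cU)^n\rangle$. Let $U\le U'$ be $\theta$-psh.
\begin{itemize}
\item We have $\mathrm{vol}(U)\le\mathrm{vol}(U')$ (Witt Nystr\"om, \cite{WN}).
\item If $b>1$ and $b^n\,\mathrm{vol}(U)>(b^n-1)\,\mathrm{vol}(U')$, then there is a $\theta$-psh function $h\not\equiv-\infty$ with $h+(b-1)U'\le bU$ (Darvas-Di Nezza-Lu, \cite[Lemma 4.3]{DDL}).
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:radius}]
By \eqref{eq:osc} and Lemma \ref{lem:glue}, the functions $\Psi_a-\rho_a$ glue to a function $\Psi(y,t)$ on $X\times\{t<t_0\}$. It is $A\omega$-psh in $(y,w)$ for some constant $A$, and it is convex in $t$. Moreover,
\begin{equation}\label{eq:osc2}
|\Psi(y',t)-\Psi_a(y,t)|\le C\quad\text{for }y\in B_a(2),\ |y'-y|_a\le e^t,\ t<t_0.
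\end{equation}
For $s>0$, we put
\[
U_s(y)=\inf_{t<t_0}\big(\Psi(y,t)-st\big).
\]
This infimum is finite at a point $y$ with $\nu(\Phi,(y,0))=0$. By Kiselman's minimum principle (\cite{Kis}), $U_s$ is $A\omega$-psh. It is non-decreasing in $s$, because $t_0<0$.

Take $\theta=(A+1)\omega$. Then $\mathrm{vol}(U_s)$ is monotone in $s$ and at least $\int_X\omega^n$. So it has a positive limit as $s\to0$, and $\mathrm{vol}(U_s)/\mathrm{vol}(U_{2s})\to1$. Given any $b>1$, we thus find, for every small enough $s$, a $\theta$-psh function $h$ with
\begin{equation}\label{eq:h}
h+(b-1)U_{2s}\le bU_s.
\end{equation}

Suppose that $y\in B_a(2)$ and $m_a(y,t)>3s$. By convexity, $\Psi_a(y,t/2)-\Psi_a(y,t)\ge3s|t|/2$. Suppose also that $t\le t_1$, where $t_1<2t_0$ is sufficiently negative in terms of $s$. For every $y'$ with $|y'-y|_a\le e^t$, \eqref{eq:osc2} then gives
\[
\Psi(y',t/2)-\Psi(y',t)\ge2s\cdot|t|/2.
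\]
By convexity again, $\tau\mapsto\Psi(y',\tau)-2s\tau$ is non-decreasing on $[t/2,t_0)$. Hence
\[
U_{2s}(y')=\inf_{\tau\le t/2}\big(\Psi(y',\tau)-s\tau+s|\tau|\big)\ge U_s(y')+s|t|/2.
\]
Together with \eqref{eq:h}, this shows that
\begin{equation}\label{eq:hball}
h(y')\le\sup_XU_{2s}+bst/2
\end{equation}
wherever $U_{2s}(y')$ is finite. Since $h$ is quasi-psh, the bound holds on the whole ball $\{|y'-y|_a\le e^t\}$.

Apply Lemma \ref{lem:bergman} to $2(n+1)h/(bs)$. We obtain a radius function $\psi_0$ of curvature $K\le C\max\{1,1/(bs)\}$. By \eqref{eq:hball}, there is a constant $C''$ such that $\psi_0(y)\le t+C''$ whenever $y\in B_a(2)$, $t\le t_1$ and $m_a(y,t)>3s$.

Put $\psi=\psi_0-l$, where $l>C''$ is so large that $\psi\le t_1$. If we had $m_a(y,\psi(y))>3s$ at some point $y\in B_a(2)\setminus Z$, the choice $t=\psi(y)$ would give $\psi(y)<\psi(y)$. So $c=3s$ satisfies the required inequality. Finally, $cK\le C\max\{s,1/b\}$, which is at most $\varepsilon$ if we choose $b$ large and then $s$ small. The last assertion follows from the monotonicity of $m_a$ in $t$.
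\end{proof}

\section{Proof of the Regularization Theorem}\label{sec:proof}

We first record a standard estimate. Let $g$ be smooth outside a proper analytic subset $Z$ and tend to $-\infty$ along $Z$, and suppose that $B\omega+dd^cg\ge0$ on $X\setminus Z$ for a constant $B>0$. For a positive closed current $S$ of bidimension $(j,j)$, we have
\begin{equation}\label{eq:mass}
\int_{X\setminus Z}S\wedge(B\omega+dd^cg)^j\le B^j\int_XS\wedge\omega^j.
\end{equation}
To see this, replace $g$ by the smooth $B\omega$-psh function $M(g,-l)$, apply Stokes' theorem and let $l\to\infty$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $L$ be a large integer. By Proposition \ref{prop:radius}, there are $c>0$ and a radius function $\psi\le t_0$ of curvature $K$ such that
\[
cKL\le1,\qquad\delta(\psi)\le L^{-1/2},\qquad m_a(y,\psi(y))\le c.
\]
By \eqref{eq:gamma} and Lemma \ref{lem:Phia}(b), we have $dd^c\varphi_a+C\omega\ge\omega+\gamma_a$. Glue the functions $\varphi_a$ by Lemma \ref{lem:glue} to a smooth function $\varphi$ on $X\setminus Z$, which is bounded above. There is a constant $A$, independent of $L$, such that the form
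\[
\Gamma=A\omega+dd^c\varphi+cL\omega_\psi=(A+2cKL)\omega+dd^c(\varphi+cL\psi)
\]
has the following property. At each point of $X\setminus Z$, there is an index $a$ with
\[
\Gamma\ge N^{-1}(\omega+\gamma_a+cL\omega_\psi).
\]
We apply Propositions \ref{prop:transform}(c) and \ref{prop:P} in that chart. They give
\begin{equation}\label{eq:final}
T_\psi+CL^{-1/2}\Gamma^p\ge0\quad\text{on }X\setminus Z.
\end{equation}
By \eqref{eq:mass}, the mass of $\Gamma^p$ is at most $(A+2)^p\int_X\omega^n$, a bound independent of $L$.

The form in \eqref{eq:final} is smooth, closed and of finite mass. We extend it by zero and put
\[
S_L=\one_ZT+T_\psi+CL^{-1/2}\Gamma^p.
\]
This is a positive closed current on $X$. It is smooth outside $Z$, and $\one_ZS_L=\one_ZT$. By Proposition \ref{prop:transform}(a), $S_L\to T$ as $L\to\infty$.

We next compare the Lelong numbers. Those of the extension of $\Gamma^p$ are bounded by a constant times its mass. So Proposition \ref{prop:transform}(b) gives
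\[
|\nu(S_L,y)-\nu(T,y)|\le CL^{-1/2}\quad\text{for }y\in Z.
\]
Now let $y\in B_a(1)\setminus Z$ and $r=r(y)$. The restriction of $H_a$ to $\{w=r\}$ is a convolution of $T$ at the scale $r$. By Lemma \ref{lem:Phia}(a) and (c), its trace at $y$ is at most $C(c/r^2)^p$. Hence the mass of $T$ in the ball of center $y$ and radius $r$ is at most $Cc^pr^{2q}$. It follows that $\nu(T,y)\le Cc^p\le C/L$, while $\nu(S_L,y)=0$.

Finally, the class $\{S_L\}-\{T\}$ tends to zero, so its harmonic representative $\alpha_L$ tends to zero uniformly. The currents $S_L-\alpha_L$ satisfy (i)--(iii).
\end{proof}

\begin{remark}
Theorem \ref{thm:main} also holds with ``closed'' replaced by ``$dd^c$-closed''. For such $T$, the right hand side of \eqref{eq:coh} is still independent of $\gamma$, the form $T_\psi$ is $dd^c$-closed, and the monotonicity formula for Lelong numbers is still valid. The only other use of closedness is the extension by zero across $Z$. By \cite[Theorem 1.3]{DS07}, such an extension $S$ satisfies $dd^cS\le0$, and hence $dd^cS=0$ by Stokes' theorem on $X$.
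\end{remark}

\section{Applications}\label{sec:applications}

\subsection{Approximation by cycles with smooth coefficients}

\begin{proof}[Proof of Theorem \ref{thm:cycles}]
If $T$ has no mass on proper analytic subsets, the currents $T_k+\varepsilon_k\omega^p$ of Theorem \ref{thm:main} have the required form with $V=X$.

In general, we remove from $T$ its restrictions to the irreducible analytic subsets that it charges, in order of increasing dimension. At each step, there are only countably many such subsets. This writes $T$ as a series of positive closed currents converging in mass. Each term is carried by an irreducible analytic set $V$ and has no mass on proper analytic subsets of $V$. So we may assume that $T$ is one such term.

Let $f:\widetilde X\to X$ be a composition of blow-ups with smooth centers over the singular locus of $V$, such that the strict transform $\widetilde V$ is smooth. Let $W$ be the image of the centers. There is a K\"ahler form on $\widetilde X$ that equals $B\omega+dd^cg$ over $X\setminus W$, where $g$ tends to $-\infty$ along $W$. By \eqref{eq:mass}, the lift of $T$ from $X\setminus W$ has finite mass. Its extension by zero is positive, closed and supported in $\widetilde V$.

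By Federer's support theorem (\cite[4.1.15]{Fed}), this extension is the direct image of a closed current $T'$ on $\widetilde V$. Using local holomorphic retractions onto $\widetilde V$, we see that $T'$ is positive. It has no mass on proper analytic subsets. If $T'$ has bidegree $(0,0)$, it is a constant. Otherwise, we apply the first case to $T'$ on $\widetilde V$ and push the approximants forward by $f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:simple}]
By Theorem \ref{thm:main}, we may assume that $T$ is smooth outside a finite set. In a coordinate ball around a singular point, write $T=dd^cU$ with $U$ real and smooth away from that point. This is possible by Hodge theory and elliptic regularity. Let $U_\epsilon$ and $T_\epsilon$ be the standard convolutions, and let $\theta$ be a cut-off function equal to $1$ near the point.

The current $T+dd^c(\theta(U_\epsilon-U))$ is closed and smooth in the ball, and it converges to $T$. It differs from the positive current $(1-\theta)T+\theta T_\epsilon$ by a form that tends to zero uniformly. Do this at each singular point and add a small multiple of $\omega^p$. For the last assertion, take a limit value of the products of smooth approximants of the two currents.
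\end{proof}

\subsection{Generic properness of intersections}
We recall that tangent currents along $\Delta$ can be computed in local holomorphic admissible coordinates (\cite{DS18}, \cite{KV}). Over $B_a(1)$, a tangent current $\T$ of $T\otimes S$ is thus the limit of the currents $T\otimes S$ written in the coordinates $(y,z)$, where $x=y+w_kz$ and $w_k\to0$ is a sequence of non-zero constants.

\begin{proof}[Proof of Theorem \ref{thm:proper}]
For $c>0$, put $E_c=\{y\in X:\nu(\Phi,(y,0))\ge c\}$. By Siu's theorem and Proposition \ref{prop:Phi}, these are proper analytic subsets. We take $\Sigma=\bigcup_{j\ge1}E_{1/j}$.

Fix a chart $a$, a number $c\in(0,1)$ and an open set $W\Subset B_a(1)\setminus E_c$. We use the constant radius function $\psi=\log|w_k|$ with $K=1$, and we put $L=1/c$. The argument of $w_k$ plays no role, since $\vartheta$ and $\beta$ are invariant under rotations. The function $m_a$ is continuous, and it decreases to $\nu(\Phi,(y,0))$ as $t\to-\infty$. So $m_a(y,\psi)<c$ on $W$ for large $k$.

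Add to $\varphi_a$ a large constant independent of $k$, and glue it with the other functions $\varphi_{a'}$ by Lemma \ref{lem:glue}. The result $\varphi$ is smooth on $X$ and differs from $\varphi_a$ by a constant on $B_a(1)$. By \eqref{eq:gamma}, the form $\Gamma=A\omega+dd^c\varphi$ is K\"ahler for a constant $A$ independent of $k$ and $c$. For $A$ large enough, Proposition \ref{prop:P} gives $P_a\le C\Gamma^p$ on $W$. Therefore
\begin{align*}
\int_{y\in W}\vartheta(z)\,(T\otimes S)\wedge\omega^{n-p-s}\wedge(\beta+2L\omega)^n&=\int_WP_a\wedge S\wedge\omega^{n-p-s}\\
&\le C\int_X\Gamma^p\wedge S\wedge\omega^{n-p-s}\le C\|S\|,
\end{align*}
where $\omega=\omega(y)$.

We have $(\beta+2L\omega)^n\ge L\omega\wedge(\beta+\omega)^{n-1}$, and the current $\T\wedge\pi_\Delta^*\omega^{n-p-s+1}$ has bidimension $(n-1,n-1)$. Letting $k\to\infty$, we see that its mass on $W\times\{|z|<1\}$ is at most $Cc\|S\|$. Now let $W$ exhaust $B_a(1)\setminus E_c$, and then let $c\to0$. The current has no mass on $(B_a(1)\setminus\Sigma)\times\{|z|<1\}$. Every dilate of $\T$ in the fibers is again a tangent current, so the restriction $|z|<1$ can be dropped.
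\end{proof}

\end{document}
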